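\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\C}{{\mathbf C}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\A}{{\mathbf A}}
\renewcommand{\P}{{\mathbf P}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\begin{document}

\title[Unirationality outside general type]{Unirationality of conic and Severi--Brauer bundles which are not of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $S$ be a smooth projective rational surface over $\C$ and let
$\alpha\in\Br\C(S)$. A \emph{Severi--Brauer bundle} of class $\alpha$ is a
complex variety $X$ with a dominant rational map $\pi:X\dashrightarrow S$
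whose generic fibre is birational to a Severi--Brauer variety of class
$\alpha$. For an irreducible curve $D\subset S$, let $e_D$ be the order of
the residue of $\alpha$ along $D$, and put
$$\Delta_S=\sum_D\Bigl(1-\frac1{e_D}\Bigr)D .$$
We say that $\alpha$ is \emph{of general type} if $K_S+\Delta_S$ is big for
every choice of the smooth projective model $S$. The other classes are those
of Kodaira dimension $-\infty$, $0$ or $1$ in the classification of Chan and
Ingalls \cite{CI}. For a standard conic bundle, $2\Delta_S$ is the
discriminant curve.

The variety $X$ is rationally connected. Whether it is unirational is an old
problem, and a negative answer is expected for very general conic bundles of
large degree; see \cite{P}, \cite{DJR}. One instance is the quotient of the
cube of the curve $y^2=x^3-x$ by the diagonal automorphism of order $4$,
studied by Ueno \cite{U} and Campana \cite{C}. Catanese, Oguiso and Truong
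\cite{COT} found a conic bundle structure on it and proved it unirational.
Colliot-Th\'el\`ene \cite{CT} then proved it rational, by computing the
residues of $\alpha$.

The rationality of conic bundles has since been decided in general.
Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ} proved Shokurov's
conjecture that a standard conic bundle with
$|2(K_S+\Delta_S)|\neq\emptyset$ is irrational. For unirationality, the
general result available is that of Koll\'ar and Mella \cite{KMe}. It requires
a pencil of rational curves meeting the discriminant in at most $7$ points.
Beyond that bound only special families have been treated; see \cite{P},
\cite{CGM}.

This note solves the unirationality problem for all Kodaira dimensions except
the largest, and for classes of any order.

\begin{theo}\label{main}
If $\alpha$ is not of general type, then $X$ is unirational. When
$2\alpha=0$, it is enough that $K_S+\frac34\Delta_S$ fail to be big on one
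smooth projective model $S$.
\end{theo}

With \cite{CKPZ}, this shows that a standard conic bundle for which
$2(K_S+\Delta_S)$ is effective but not big is always unirational and never
rational.

The threefold of Ueno and Campana carries an action of ${\rm GL}_3(\Z[i])$
with a dense orbit, and such actions are the reason why these quotients are
studied in dynamics \cite{OT}. Our second theorem says that this much
symmetry always forces unirationality.

\begin{theo}\label{dyn}
Let $X$ be a Severi--Brauer bundle over a rational surface. Then $X$ is
unirational in each of the following cases:

{\rm (i)} the group ${\rm Bir}(X)$ has a Zariski dense orbit;

{\rm (ii)} some normal projective model of $X$ has a surjective endomorphism
with a Zariski dense orbit.

More precisely, if $X$ is not unirational, there is a finite group
$G\subset{\rm Bir}(S)$ such that every birational self-map of $X$, and every
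surjective endomorphism of a normal projective model of $X$, preserves the
fibration $\pi$ and acts on $S$ by an element of $G$.
\end{theo}

The general problem remains open. In particular, nothing is proved here about
conic bundles over $\P^2$ with general discriminant of degree at least $9$.

The proof of Theorem \ref{main} starts with the minimal model program of
\cite{CI}, of which we prove the version we need. This leads either to a
pencil of rational curves with little ramification, or to a pencil of curves
of genus one whose generic member carries none. In the first case we use
\cite{KMe} for classes of order $2$, and an explicit change of variable for
the others. In the second case the ramification may consist of arbitrarily
many members of the pencil, and \cite{KMe} does not apply in general; for
conic bundles, this is the new case. There we divide the genus one curve in
its Weil--Ch\^atelet group, in such a way that the total space stays
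rational. Killing Brauer classes by a change of variable goes back to Mestre
\cite{M}, and multiplication along an elliptic pencil is used to produce
multisections in \cite{KMe}.

\section{Reminders}

Throughout, $K=\C(t)$. For the Brauer group of a field we refer to \cite{GSz}.

\medskip

Let $v$ be a divisorial valuation of a function field $F$ over $\C$. It
defines a residue map $\partial_v:\Br F\to H^1(\kappa(v),\Q/\Z)$. If $w$ is
a divisorial valuation of an extension $F'$ of $F$, lying over $v$ with
ramification index $r$, then
\begin{equation}\label{res}
\partial_w(\alpha_{F'})=r\cdot\res_{\kappa(w)/\kappa(v)}\partial_v(\alpha).
\end{equation}
On a smooth curve $C$ over $K$, a class of $\Br K(C)$ with no residue lies in
$\Br C$. By the theorems of Faddeev and Tsen,
\begin{equation}\label{tsen}
\Br\A^1_K=\Br K=0 .
\end{equation}

The residues of $\alpha\in\Br\C(S)$ satisfy a reciprocity law
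\cite[\S 3, Thm.~1]{AM}. The class $\partial_D\alpha$ defines a connected
cyclic cover of degree $e_D$ of the normalization of $D$. At each point of
the normalization it has a local invariant in $\Q/\Z$, whose order is the
ramification index of the cover. For every $P\in S$, the invariants of all
the branches of curves through $P$ add up to zero. As $S$ is rational, every
family of residues satisfying this condition comes from a unique class.

\medskip

By Amitsur's theorem \cite[Thm.~5.4.1]{GSz}, the kernel of
$\pi^*:\Br\C(S)\to\Br\C(X)$ is generated by $\alpha$. The next statement is
Enriques' criterion.

\begin{prop}\label{enriques}
Let $Y\dashrightarrow S$ be a dominant map from a unirational variety. If
$\alpha$ vanishes in $\Br\C(Y)$, then $X$ is unirational.
\end{prop}

Indeed, the pull-back of $X$ to $Y$ is birational to the product of $Y$ with
a projective space, and it dominates $X$.

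\medskip

Suppose that $\C(S)=K(s)$. We call \emph{number of poles} of $\alpha$ the sum
of the degrees of the closed points of $\P^1_K$ at which it has a nonzero
residue.

\begin{prop}[Koll\'ar--Mella]\label{seven}
If $2\alpha=0$ and $\alpha$ has at most $7$ poles, then $X$ is unirational.
\end{prop}

The field $K(s)$ is $C_2$, so by the theorems of Merkurjev and Albert
$\alpha$ is the class of a conic. A relatively minimal model of this conic
over $\P^1_K$ has at most $7$ singular geometric fibres, and it has a
$K$-point by Tsen's theorem. Any such surface is $K$-unirational
\cite[Cor.~8]{KMe}. Now apply Proposition \ref{enriques}.

\medskip

We need the theory of Ogg and Shafarevich for rational elliptic surfaces
\cite[Ch.~V, \S\S 4 and 6]{CD}. For $x\in\P^1(\C)$, let $K_x$ be the
completion of $K$ at $x$.

\begin{prop}\label{OS}
Let $C$ be a smooth projective curve of genus one over $K$ whose function
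field is purely transcendental over $\C$. Let $E$ be its Jacobian.

{\rm (i)} Localization gives an isomorphism
$H^1(K,E)\to\bigoplus_x H^1(K_x,E)$, and each $H^1(K_x,E)$ is divisible.

{\rm (ii)} The function field of a torsor under $E$ is purely transcendental
over $\C$ if and only if at most one of its local classes is nonzero.
\end{prop}

The order of the local class at $x$ is the multiplicity of the fibre at $x$
of the relatively minimal model. The surfaces in (ii) are the Halphen
surfaces.

\medskip

Finally, we use abundance for surfaces in the following form \cite{F}. Let
$B$ be a $\Q$-divisor with coefficients in $[0,1]$ on a smooth projective
surface $S$. If $K_S+B$ is nef, it is semiample. No assumption on the
singularities of $B$ is required.

\section{The computation}

We first choose a good model of the surface.

\begin{prop}\label{model}
Let $c\in\Q$, with $0<c\le1$. Suppose that $K_S+c\Delta_S$ is not big on some
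smooth projective model. Then there is a smooth projective model $S$ of one
of the following kinds.

{\rm (a)} There is a morphism $S\to\P^1$ whose general fibre $\Gamma$ is a
smooth rational curve with $c\Delta_S\cdot\Gamma\le2$.

{\rm (b)} $S=\P^2$ and $c\deg\Delta_S\le3$.

{\rm (c)} There is a morphism $S\to\P^1$ whose general fibre $\Gamma$ is a
smooth curve of genus one with $\Delta_S\cdot\Gamma=0$.
\end{prop}

\begin{proof}
Among the models on which $L=K_S+c\Delta_S$ is not big, take one of least
Picard number, and write $\Delta=\Delta_S$. We claim that no irreducible curve
$Z$ satisfies both $Z^2<0$ and $L\cdot Z<0$.

Let $Z$ be such a curve, and suppose first that $K_S\cdot Z<0$. Then $Z$ is a
$(-1)$-curve. If $\sigma:S\to S_1$ contracts it, we have
$$L=\sigma^*(K_{S_1}+c\Delta_{S_1})+aZ,\qquad a=-L\cdot Z>0 .$$
So $K_{S_1}+c\Delta_{S_1}$ is not big, contrary to the choice of $S$.

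Suppose now that $K_S\cdot Z\ge0$. Then $\Delta\cdot Z<0$. Thus $Z$ is a
component of $\Delta$, and $(K_S+\Delta)\cdot Z\le L\cdot Z<0$. Put $e=e_Z$
and $\Delta=(1-1/e)Z+\Delta'$. Adjunction gives
\begin{equation}\label{adj}
0>(K_S+\Delta)\cdot Z=2p_a(Z)-2+\Delta'\cdot Z-Z^2/e .
\end{equation}
Hence $Z$ is a smooth rational curve, and $Z^2\le-2$ because
$K_S\cdot Z\ge0$. Let $e_P$ be the ramification index at $P\in Z$ of the cover
defined by $\partial_Z\alpha$. Hurwitz's formula gives
$\sum_P(1-1/e_P)\ge2-2/e$. Moreover
$$(\Delta'\cdot Z)_P\ge1-1/e_P .$$
Indeed, if no component of $\Delta'$ passes through $P$, reciprocity gives
$e_P=1$. If exactly one component $D$ does, it gives $e_P\mid e_D$. If at
least two do, the left side is at least $1$. So $\Delta'\cdot Z\ge2-2/e$, and
the right side of \eqref{adj} is nonnegative. This contradiction proves the
claim.

Suppose that $L$ is not nef. It is negative on an extremal ray $R$ of the
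closed cone of curves. An irreducible curve $Z$ with $Z\cdot R<0$ would span
$R$ and have $Z^2<0$, which the claim excludes. So $\Delta\cdot R\ge0$ and
$K_S\cdot R<0$, and $R$ is not spanned by a $(-1)$-curve. By Mori's theorem
\cite[Thm.~1.28]{KMo}, either $R$ is spanned by the fibre of a ruling or
$S=\P^2$. We are in case (a) or (b).

Suppose that $L$ is nef. If $L\equiv0$, we are again in case (a) or (b), since
a rational surface other than $\P^2$ has a morphism to $\P^1$ with general
fibre $\P^1$. Otherwise, $L$ being semiample and not big, a multiple of it
defines a morphism with connected fibres onto a curve, which must be $\P^1$.
The general fibre satisfies $2g(\Gamma)-2+c\Delta\cdot\Gamma=0$, and we are in
case (a) or (c).
\end{proof}

The next two propositions construct rational surfaces on which $\alpha$
vanishes.

\begin{prop}\label{three}
Let $\alpha\in\Br K(s)$ be a class of order $n$ with at most $3$ poles. There
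is a homography $g\in{\rm PGL}_2(K)$ such that the substitution $s=g(u^n)$
sends $\alpha$ to $0\in\Br K(u)$.
\end{prop}

\begin{proof}
After adding rational points and changing the coordinate $s$, we may suppose
that $\alpha$ has no residue outside a closed subscheme
${\rm Spec}\,M\subset\A^1_K$, where $M$ is an \'etale $K$-algebra of degree
$3$. Let $\rho\in M$ be the value of $s$. Once an $n$-th root of unity is
chosen, the residues of $\alpha$ are given by the class of an element
$d\in M^\times$ modulo $M^{\times n}$.

Write $d_1,d_2,d_3$ and $\rho_1,\rho_2,\rho_3$ for the images of $d$ and
$\rho$ under the three $K$-homomorphisms $M\to\overline K$. The map
$z\mapsto dz^n$ is dominant on the affine space attached to $M$, and $K$ is
infinite. We may therefore choose $d$ in its class so that the $d_i$ are
distinct. There is then a unique homography $g$ with $g(d_i)=\rho_i$ for all
$i$. The Galois group permutes the pairs $(d_i,\rho_i)$, so $g$ is defined
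over $K$.

Put $s=g(u^n)$. At a closed point of the $u$-line lying over
${\rm Spec}\,M$, the image of $d$ in the residue field is $u^n$. By
\eqref{res}, the pull-back of $\alpha$ has no residue at such a point, nor at
any other. It vanishes by \eqref{tsen}.
\end{proof}

\begin{prop}\label{genusone}
Let $C$ be a smooth projective curve of genus one over $K$ whose function
field is purely transcendental over $\C$, and let $\alpha\in\Br C$. There is
a curve $C'$ with the same properties and a finite $K$-morphism $h:C'\to C$
such that $h^*\alpha=0$.
\end{prop}

\begin{proof}
Let $E$ be the Jacobian of $C$. Since $\Br K=0$ and $\Br\overline C=0$, the
Hochschild--Serre spectral sequence gives an injection
$$\Br C\hookrightarrow H^1(K,\Pic\overline C),$$
functorial in $C$. From the exact sequence
$0\to E(\overline K)\to\Pic\overline C\to\Z\to0$ and the vanishing of
$H^1(K,\Z)$, we see that the image of $\alpha$ comes from a class
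$a\in H^1(K,E)$. Let $N$ be the order of $a$.

By Proposition \ref{OS}(ii), the class $[C]\in H^1(K,E)$ is locally trivial
outside one point $x\in\P^1(\C)$. By Proposition \ref{OS}(i), there is a
torsor $C'$ under $E$ which is also locally trivial outside $x$ and satisfies
$$N[C']=[C].$$
By Proposition \ref{OS}(ii) again, the function field of $C'$ is purely
transcendental over $\C$.

The relation $N[C']=[C]$ provides a $K$-morphism $h:C'\to C$ with
$h(y+p)=h(y)+Np$ for $y\in C'(\overline K)$ and $p\in E(\overline K)$. The map
$h^*:\Pic^0\overline C\to\Pic^0\overline{C'}$ is the isogeny dual to
multiplication by $N$ on $E$, so it is multiplication by $N$. The image of
$h^*\alpha$ in $H^1(K,\Pic\overline{C'})$ thus comes from $Na=0$. Hence
$h^*\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\alpha\ne0$. Apply Proposition \ref{model} with $c=3/4$ if
$2\alpha=0$, and with $c=1$ otherwise. (If $K_S+\Delta_S$ is not big, neither
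is $K_S+\frac34\Delta_S$.)

In case (c), the class $\alpha$ has no residue on the generic fibre of
$S\to\P^1$. We conclude by Propositions \ref{genusone} and \ref{enriques}.

In case (a), the generic fibre is $\P^1_K$. Let $r$ be the number of poles of
$\alpha$. If $2\alpha=0$, then $3r/8\le2$ and Proposition \ref{seven}
applies. If $2\alpha\ne0$, then by \eqref{tsen} one of the residues on
$\P^1_K$ has order at least $3$. So $\frac23+\frac12(r-1)\le2$, whence
$r\le3$. We conclude by Propositions \ref{three} and \ref{enriques}.

There remains case (b). Let $\beta\in\Br\C(\P^2)$ be any class ramified along
a reduced curve $D$ of degree $\delta\geq 1$. Blow up a smooth point of $D$.
By reciprocity, the residue of $\beta$ along the exceptional line is ramified
at one point at most, so it is zero. With respect to the pencil of lines
through the chosen point, $\beta$ therefore has at most $\delta-1$ poles. In
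view of \eqref{tsen}, this forces $\delta\ge3$.

Now let $\delta$ be the degree of the ramification curve of $\alpha$. If
$2\alpha=0$, then $3\delta/8\le3$. We get at most $7$ poles, and Proposition
\ref{seven} applies.

Suppose that $2\alpha\ne0$. This class is ramified exactly along the curves
with $e_D\ge3$, so their total degree is at least $3$. Consequently
$$3\ge\deg\Delta_S\ge\frac\delta2+3\Bigl(\frac23-\frac12\Bigr),$$
and $\delta\le5$. If $\delta=5$, equality holds throughout: the curves with
$e_D=3$ have total degree $3$, and the remaining components have $e_D=2$. The
class $3\alpha$ is then ramified along a curve of degree $2$, which is
impossible. So $\delta\le4$, we get at most $3$ poles, and Propositions
\ref{three} and \ref{enriques} finish the proof.
\end{proof}

{\em Remark.} Let $S$ be a Halphen surface of index $m\ge1$, so that its
fibres belong to $|-mK_S|$. Let $D$ be a union of $r$ smooth fibres, and
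choose a connected \'etale double cover of each. These covers are the residues
of a class of order $2$, which defines a conic bundle $X$. The divisor
$2K_S+D\sim(2-rm)K_S$ is not big, so $X$ is unirational. For $m=1$ one may
take for $h$ multiplication by $2$, which has degree $4$ whatever the value
of $r$.

On the other hand, let $S'\to S$ be any smooth projective model over $S$, and
let $D'$ be the strict transform of $D$. As $D$ is smooth, $rmK_{S'}+D'$ is
linearly equivalent to an effective divisor. So $\alpha$ has at least $2rm$
poles with respect to every pencil of rational curves. For $rm\ge4$, the
hypothesis of Proposition \ref{seven} is never satisfied.

\section{Self-maps}

We deduce Theorem \ref{dyn} from Theorem \ref{main} by three lemmas. The first
adapts the classical argument on pluricanonical representations
\cite[\S 14]{U}.

For a divisorial valuation $v$ of $\C(S)$, let $e_v$ be the order of
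$\partial_v\alpha$. For $m$ a positive multiple of the order of $\alpha$, let
$V_m$ be the space of rational $m$-canonical forms $\omega$ such that
$$\ord_v\omega\ge-m(1-1/e_v)\quad\hbox{for all } v.$$
Let $G$ be the set of birational self-maps $\psi$ of $S$ such that
$\psi^*\alpha$ is a multiple of $\alpha$. Such a $\psi^*\alpha$ has the same
order as $\alpha$, so it generates the same subgroup. Thus $G$ is a group. It
preserves the function $v\mapsto e_v$, and hence each $V_m$.

\begin{lem}\label{finite}
Suppose that $\alpha$ is of general type. Then for some $m$ the quotients of
elements of $V_m$ generate the field $\C(S)$, and the group $G$ is finite.
\end{lem}

\begin{proof}
Choose a model $S_0$ on which the support of $\Delta_{S_0}$ has simple normal
crossings. The pair $(S_0,\Delta_{S_0})$ is klt, so only finitely many
divisorial valuations have negative discrepancy \cite[Prop.~2.36]{KMo}. Let
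$S\to S_0$ be a smooth projective model on which all of them are centred at
curves. A section of $m(K_S+\Delta_S)$ is also a section of
$m(K_{S_0}+\Delta_{S_0})$, so it has no pole along any valuation which is
exceptional over $S$. Therefore
$$V_m=H^0(S,m(K_S+\Delta_S)).$$
As $K_S+\Delta_S$ is big, we can fix $m$ such that $V_m$ defines a birational
map from $S$ onto a surface $Y\subset\P^N$.

Let $H$ be the group of birational self-maps of $S$ which preserve $V_m$. It
contains $G$ and acts faithfully on $V_m$. Inside the stabilizer of $Y$ in
${\rm PGL}_{N+1}(\C)$, it is the closed subgroup of elements which preserve
$V_m$ as a space of rational forms on $Y$. So $H$ is a linear algebraic group,
acting algebraically on $V_m$. This action preserves the function
$$\omega\mapsto\int_{S_0}|\omega|^{2/m},$$
which is finite because $(S_0,\Delta_{S_0})$ is klt, and which is continuous,
homogeneous, and positive away from $0$. The image of $H$ in ${\rm GL}(V_m)$
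is thus a bounded algebraic subgroup. It is therefore finite.
\end{proof}

\begin{lem}\label{descend}
Suppose that $X$ is not unirational, and let $\phi:X\dashrightarrow X$ be a
dominant map. There is a dominant map $\psi:S\dashrightarrow S$ with
$\pi\phi=\psi\pi$, and $\psi^*\alpha$ is a multiple of $\alpha$.
\end{lem}

\begin{proof}
We may suppose that $X$ is a Severi--Brauer scheme over an open subset of
$S=\P^2$. Put $f=\pi\phi$. Let $x\in X$ be a point at which $\phi$ is defined
and $f$ is a submersion. For each line $\ell$ through $\pi(x)$, the variety
$X_\ell=\pi^{-1}(\ell)$ is rational, by Tsen's theorem. If the restriction of
$f$ to $X_\ell$ were dominant, it would kill $\alpha$, since it factors
through $X$. Then $X$ would be unirational by Proposition \ref{enriques}.

So $df_x$ has rank at most $1$ on the hyperplane $T_xX_\ell$, and this
hyperplane contains $\ker df_x$. Taking two lines, we get
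$\ker df_x=\ker d\pi_x$. Hence $f$ is constant on the general fibre of $\pi$,
which gives $\psi$. Finally $\pi^*\psi^*\alpha=\phi^*\pi^*\alpha=0$, and we
apply Amitsur's theorem.
\end{proof}

The proof of the last lemma uses the Chow reduction of a fibration, as in
\cite{N}.

\begin{lem}\label{endo}
Suppose that $\alpha$ is of general type and that $X$ is normal and
projective. Let $\phi:X\to X$ be a surjective morphism such that
$\pi\phi=\psi\pi$ for some map $\psi:S\dashrightarrow S$. Then $\psi$ is
birational.
\end{lem}

\begin{proof}
Like any surjective endomorphism of a projective variety, $\phi$ is finite.
The closures of the general fibres of $\pi$ define a generically injective map
from $S$ to the Chow variety of $X$. Let $T$ be the normalization of the
closure of its image. This is a normal projective model of $S$, and it
parametrizes cycles $Z_s$ in a finite-to-one way.

There is an integer $q>0$ such that $\phi_*Z_s=qZ_{s'}$ for a general point
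$(s,s')$ of the graph of $\psi$. By continuity this holds on the closure of
the graph in $T\times T$. Thus $Z_s$ determines $Z_{s'}$. Since $\phi$ is
finite, $Z_{s'}$ also determines $Z_s$ up to finitely many choices. Both
projections of the closed graph are therefore finite, and by Zariski's main
theorem $\psi$ is a finite endomorphism of $T$. Let $X'$ be the normalization
of the closed graph of $\pi$ in $T\times X$. The pair $(\psi,\phi)$ induces a
finite endomorphism $\phi'$ of $X'$ above $\psi$.

For an irreducible curve $D\subset T$, consider the fibre of $X'\to T$ at the
generic point of $D$. If it is geometrically irreducible, let $\mu_D$ be its
multiplicity. Otherwise put $\mu_D=\infty$. We have $\mu_D=1$ for almost all
$D$. If $\mu_D$ is finite, then $\C(D)$ is algebraically closed in the
function field of the reduced fibre. Since $\pi^*\alpha=0$, formula
\eqref{res} gives $e_D\mid\mu_D$. In all cases,
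\begin{equation}\label{emu}
e_D\le\mu_D .
\end{equation}

Let $D'\subset T$ be an irreducible curve, let $D=\psi(D')$, and let $r$ be
the ramification index of $\psi$ along $D'$. We claim that
\begin{equation}\label{mu}
r/\mu_D\ge1/\mu_{D'} .
\end{equation}
We may assume that $\mu_{D'}$ is finite. Over the discrete valuation ring of
$D'$, the scheme $X'\times_{T,\psi}T$ is flat with integral generic fibre. It
is therefore integral, and the finite map to it from $X'$ is surjective. So
the fibre of $X'$ over the generic point of $D$ is geometrically irreducible
too. If $r'$ is the ramification index of $\phi'$ along the divisor above
$D'$, then $r\mu_{D'}=r'\mu_D$. This proves \eqref{mu}.

Take $m$ as in Lemma \ref{finite}. Let $W$ be the space of rational
$m$-canonical forms $\omega$ with $\ord_D\omega+m\ge m/\mu_D$ for every
irreducible curve $D\subset T$. It has finite dimension, and it contains $V_m$
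by \eqref{emu}. For $\omega\in W$, inequality \eqref{mu} gives
$$\ord_{D'}\psi^*\omega+m=r(\ord_D\omega+m)\ge m/\mu_{D'} .$$
So $\psi^*$ is an injective endomorphism of $W$, hence a bijective one. As the
quotients of elements of $W$ generate $\C(S)$, we obtain
$\psi^*\C(S)=\C(S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dyn}]
Suppose that $X$ is not unirational. By Theorem \ref{main}, the class $\alpha$
is of general type, so $G$ is finite by Lemma \ref{finite}. Let $\phi$ be a
birational self-map of $X$, or a surjective endomorphism of a normal
projective model. By Lemma \ref{descend}, it induces a self-map $\psi$ of $S$
which sends $\alpha$ to one of its multiples. This map is birational: in the
first case because $\phi^{-1}$ descends too, and in the second by Lemma
\ref{endo}. So $\psi\in G$.

All these maps $\phi$ thus leave invariant the map $X\dashrightarrow S/G$,
whose image is a surface. This excludes (i) and (ii).
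\end{proof}

\end{document}
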